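\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\en}{\mathrm{en}}
\renewcommand{\wr}{\mathbin{\mathrm{wr}}}

\begin{document}
\title[The optimal bound for a vertex-stabiliser]{The optimal bound for the size of a vertex-stabiliser in a locally semiprimitive graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite connected $G$-vertex-transitive graph of valency $d$ whose local action is primitive, quasiprimitive or semiprimitive. Conjectures of Weiss, of Praeger, and of Poto\v{c}nik, Spiga and Verret ask for a function of $d$ bounding the order of a vertex-stabiliser $G_\alpha$. We determine the best such function: for all large $d$ it is $d!(d-1)!$. Unless the local action contains $\Alt(d)$, the bound drops to $2^{O(\sqrt d\log d)}$, and the subgroup fixing both ends of an edge and all their neighbours always has order $2^{O(\sqrt d)}$. Both estimates are sharp up to the implied constants. We also show that only the identity of $G$ fixes pointwise a ball of radius $C\log^3d$, for an absolute constant $C$.

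The proofs rest on a convexity property of the filtrations of a finite $p$-group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

This paper is about the family $\mathcal{S}(d)$ defined below. A transitive permutation group is \emph{semiprimitive} if each of its intransitive normal subgroups is semiregular. All primitive and quasiprimitive groups have this property.

\begin{definition}\label{def:Sd}
Let $d\geq 3$. We write $(\Gamma,G)\in\mathcal{S}(d)$ when $\Gamma$ is a connected graph of valency $d$, the group $G\leq\Aut(\Gamma)$ is transitive on the vertex set $V\Gamma$, and the group $L$ induced by a vertex-stabiliser $G_\alpha$ on the neighbourhood $\Gamma(\alpha)$ is semiprimitive. We call $L$ the \emph{local action}.
\end{definition}

Our aim is to find out how large $G_\alpha$ can be for a pair in $\mathcal{S}(d)$. One more definition is needed to state the answer.

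\begin{definition}\label{def:kernels}
We denote by $G_\alpha^{[r]}$ the subgroup of $G$ fixing every vertex at distance at most $r$ from $\alpha$. For an edge $\{\alpha,\beta\}$, the \emph{edge kernel} is $G_{\alpha\beta}^{[1]}=G_\alpha^{[1]}\cap G_\beta^{[1]}$.
\end{definition}

The quotient $G_\alpha/G_\alpha^{[1]}$ is $L$, and $G_\alpha^{[1]}/G_{\alpha\beta}^{[1]}$ embeds in a point stabiliser of $L$. Hence
\begin{equation}\label{eq:basic}
|G_\alpha|\leq \frac{|L|^2}{d}\,|G_{\alpha\beta}^{[1]}|.
\end{equation}
Theorems~\ref{thm:main} and~\ref{thm:kernel} are our main results. Logarithms are to base $2$.

\begin{theorem}\label{thm:main}
There are absolute constants $d_0$ and $C$ such that the following hold for all $d\geq d_0$ and all $(\Gamma,G)\in\mathcal{S}(d)$.
\begin{description}
\item[$(1)$] $|G_\alpha|\leq d!(d-1)!$, with equality if and only if $G_\alpha\cong\Sym(d)\times\Sym(d-1)$.
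\item[$(2)$] If the local action does not contain $\Alt(d)$, then $|G_\alpha|\leq 2^{C\sqrt d\log d}$.
\end{description}
\end{theorem}

\begin{theorem}\label{thm:kernel}
There is an absolute constant $C$ such that the following hold for all $d\geq3$, all $(\Gamma,G)\in\mathcal{S}(d)$ and every edge $\{\alpha,\beta\}$.
\begin{description}
\item[$(1)$] $|G_{\alpha\beta}^{[1]}|\leq 2^{C\sqrt d}$.
\item[$(2)$] If no composition factor of the local action is an alternating group of degree greater than $\log d$, then $|G_{\alpha\beta}^{[1]}|\leq 2^{C\log^6 d}$.
\item[$(3)$] $G_\alpha^{[r]}=1$ whenever $r\geq C\log^3d$.
\end{description}
\end{theorem}

The bound in Theorem~\ref{thm:main}~$(1)$ is attained for every $d$ (Example~\ref{ex:1}). Theorem~\ref{thm:main}~$(2)$ and Theorem~\ref{thm:kernel}~$(1)$ are best possible apart from the value of $C$ (Example~\ref{ex:2}). In Theorem~\ref{thm:kernel}~$(2)$ the exponent $6$ cannot be replaced by any number less than $2$ (Example~\ref{ex:3}). All these examples are locally primitive.

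\subsection{The Weiss and Praeger conjectures}
Weiss~\cite{Weiss} conjectured in 1978 that $|G_\alpha|$ is bounded in terms of $d$ when the local action is primitive. Praeger~\cite{PConj} proposed the same statement for quasiprimitive local actions. Poto\v{c}nik, Spiga and Verret~\cite{PSV} extended it to semiprimitive ones, and they showed that no other transitive local action can give a bound.

The Weiss conjecture is known for $2$-transitive local actions, where the work of Weiss and Trofimov gives $G_\alpha^{[6]}=1$ (see~\cite{Tr03}), and for affine ones~\cite{Spiga16}. Trofimov~\cite{Tr22} reduced it to local actions of almost simple and product action type. Some semiprimitive cases are treated in~\cite{GM,PSV}. From the global side, Praeger, Spiga and Verret~\cite{PrSV} reduced the conjectures of Weiss and Praeger to questions about vertex-transitive simple groups. Praeger, Pyber, Spiga and Szab\'o~\cite{PPSS} then proved the Weiss conjecture for groups $G$ with composition factors of bounded rank. We know of no published proof of any of the three conjectures in full.

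The paper~\cite{PrSV} was our starting point, although our arguments are local and do not pass through its reduction. Theorem~\ref{thm:main} identifies the least function that works in each of the three conjectures, for all large $d$. It depends on the classification of finite simple groups, but only through facts about the local action. If one does not ask for the best function, the classification can be avoided.

\begin{corollary}\label{cor:all}
If $(\Gamma,G)\in\mathcal{S}(d)$, then $|G_\alpha|\leq d!(d-1)!\,2^{50d^4}$.
\end{corollary}

We have not computed $d_0$. Some lower bound on $d$ is needed in Theorem~\ref{thm:main}, since Tutte's $8$-cage has $d=3$ and $|G_\alpha|=48$. We also do not know whether the radius in Theorem~\ref{thm:kernel}~$(3)$ has to grow.

\begin{problem}
Is there an absolute constant $r$ such that $G_\alpha^{[r]}=1$ for every $d$ and every $(\Gamma,G)\in\mathcal{S}(d)$?
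\end{problem}

\subsection{The method}
A non-trivial edge kernel is a $p$-group. This theorem goes back to Thompson~\cite{Thompson}, Wielandt and Gardiner~\cite{Gard}, and it is due to Spiga~\cite{Spiga12} for semiprimitive local actions. We study $O_p(G_\alpha^{[1]})$ through its filtrations, in the sense of Lazard~\cite{Lazard}. Each filtration has a degree, and any two filtrations have a mean whose degree is the average of theirs. We average filtrations of nearly maximal degree coming from neighbouring vertices. If the maximal degree is large, this produces a non-identity element of the edge kernel whose centraliser is edge-transitive, which is impossible.

Extracting a canonical subgroup from an extremal problem is the idea behind the Thompson subgroup and the Chermak--Delgado measure~\cite{CD}. Glauberman~\cite{Glauberman} has considered extremal problems for central series. The use of convexity to single out one filtration is modelled on Kempf's work~\cite{Kempf}. The subgroups $V_\alpha^i$ in Section~\ref{sec:local} are a standard device of the amalgam method~\cite{Gold}.

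\subsection{Structure of the paper}
Section~\ref{sec:filt} develops the properties of filtrations that we need. In Section~\ref{sec:local} we bound the edge kernel in terms of three parameters of the local action (Theorem~\ref{thm:general}) and deduce Corollary~\ref{cor:all}. The auxiliary lemmas of Section~\ref{sec:aux} estimate these parameters. Theorems~\ref{thm:main} and~\ref{thm:kernel} are proved in Section~\ref{sec:proofs}, and the examples are in Section~\ref{sec:examples}.

Groups and graphs are finite throughout, and graphs are simple. For standard facts on subnormal subgroups and components we refer to~\cite{KS}.

\section{Filtrations}\label{sec:filt}

\begin{definition}\label{def:filt}
A \emph{filtration} of a group $Q$ is a function $\omega$ on $Q$ with $\omega(1)=\infty$ and $0\leq\omega(x)\leq1$ for $x\neq1$, such that
\[
\omega(xy^{-1})\geq\min\{\omega(x),\omega(y)\}\quad\text{and}\quad\omega([x,y])\geq\omega(x)+\omega(y)
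\]
for all $x,y\in Q$. We put $F(\omega,t)=\{x\in Q\mid\omega(x)\geq t\}$. The \emph{degree} and the \emph{energy} of $\omega$ are
\[
\deg\omega=\int_0^1\log|F(\omega,t)|\,dt\quad\text{and}\quad \en(\omega)=\int_0^1 2t\log|F(\omega,t)|\,dt .
\]
\end{definition}

The sets $F(\omega,t)$ are normal subgroups of $Q$, with $F(\omega,0)=Q$ and $F(\omega,t)=1$ for $t>1$, and
\[
[F(\omega,s),F(\omega,t)]\leq F(\omega,s+t).
\]
Conversely, a decreasing left-continuous family of subgroups with these properties comes from a unique filtration. Note that $x$ and $y$ commute whenever $\omega(x)+\omega(y)>1$.

The filtrations of $Q$ form a closed subset of $[0,1]^{Q\setminus\{1\}}$. Degree and energy are continuous on this set: if $\omega$ and $\omega'$ differ by at most $\eta$ everywhere, then $F(\omega,t+\eta)\leq F(\omega',t)$ for all $t$. So we may define
\[
\Psi(Q)=\max\{\deg\omega\mid\omega\text{ is a filtration of }Q\}.
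\]

\begin{lemma}\label{lemma:psi}
Let $Q$ be a non-trivial $p$-group.
\begin{description}
\item[$(a)$] If $A$ is an abelian normal subgroup of $Q$, then $\log|A|\leq\Psi(Q)$. In particular, $\Psi(Q)>0$.
\item[$(b)$] For every filtration $\omega$ of $Q$ there is $x\neq1$ with $\omega(x)\geq\deg\omega/\Psi(Q)$.
\end{description}
\end{lemma}

\begin{proof}
For $(a)$, take the filtration equal to $1$ on $A\setminus\{1\}$ and to $0$ outside $A$. For $(b)$, let $h$ be the largest finite value of $\omega$. If $h=0$, then $\deg\omega=0$. Otherwise $\omega/h$ is a filtration of degree $\deg\omega/h$, so $\deg\omega\leq h\Psi(Q)$.
\end{proof}

\begin{lemma}\label{lemma:mean}
Any two filtrations $\omega,\omega'$ of a group $Q$ have a \emph{mean}: a filtration $\mu$ of $Q$ with the following properties.
\begin{description}
\item[$(a)$] $\deg\mu=(\deg\omega+\deg\omega')/2$.
\item[$(b)$] If $\omega\neq\omega'$, then $\en(\mu)<(\en(\omega)+\en(\omega'))/2$.
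\item[$(c)$] If $\mu(x)\geq1-\eta$, then $\omega(x)\geq1-2\eta$ and $\omega'(x)\geq1-2\eta$.
\item[$(d)$] $F(\mu,t)\leq F(\omega,t)F(\omega',t)$ for all $t$.
\end{description}
\end{lemma}

\begin{proof}
Let $0=a_1<\dots<a_u$ consist of $0$ and the finite values of $\omega$. Define $0=b_1<\dots<b_v$ likewise from $\omega'$. Put $A_i=F(\omega,a_i)$, $B_j=F(\omega',b_j)$ and $A_{u+1}=B_{v+1}=1$, and set
\[
N_{i,j}=A_i\cap B_j,\qquad C_t=\prod_{a_i+b_j\geq2t}N_{i,j}.
\]
The $N_{i,j}$ are normal in $Q$. The commutator $[N_{i,j},N_{i',j'}]$ lies in
\[
F(\omega,a_i+a_{i'})\cap F(\omega',b_j+b_{j'}).
\]
This group is trivial or equals some $N_{i'',j''}$ with $a_{i''}\geq a_i+a_{i'}$ and $b_{j''}\geq b_j+b_{j'}$. Hence $[C_s,C_t]\leq C_{s+t}$, and there is a filtration $\mu$ with $F(\mu,t)=C_t$.

If $a_i+b_j\geq2-2\eta$, then $a_i,b_j\geq1-2\eta$, because both are at most $1$. This gives $(c)$. If $a_i+b_j\geq2t$, then $a_i\geq t$ or $b_j\geq t$. This gives $(d)$.

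For $1\leq i\leq u$ and $1\leq j\leq v$, let $m_{i,j}=\log|N_{i,j}:N_{i+1,j}N_{i,j+1}|$. Call a set $I$ of such pairs \emph{upper} if it is closed under increasing either coordinate.

\smallskip
\noindent\textsc{Claim. }If $I$ is upper, then $\log|\prod_{(i,j)\in I}N_{i,j}|=\sum_{(i,j)\in I}m_{i,j}$.

\noindent We use induction on $|I|$, the case $I=\emptyset$ being clear. Take a minimal element $(i,j)$ of $I$, and let $M$ be the product belonging to the upper set $I\setminus\{(i,j)\}$. Every pair $(i',j')$ in this set has $i'>i$ or $j'>j$, so
\[
N_{i+1,j}N_{i,j+1}\leq M\leq A_{i+1}B_{j+1}.
\]
Two applications of the modular law give $A_{i+1}B_{j+1}\cap A_i\cap B_j=N_{i+1,j}N_{i,j+1}$. Thus $M\cap N_{i,j}=N_{i+1,j}N_{i,j+1}$, and $\log|MN_{i,j}|=\log|M|+m_{i,j}$.~$_\blacksquare$

\smallskip
The Claim applies to $F(\omega,t)$, to $F(\omega',t)$ and to $C_t$. Integrating over $t$, we find that the degrees of $\omega$, $\omega'$ and $\mu$ are
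\[
\sum m_{i,j}a_i,\qquad\sum m_{i,j}b_j,\qquad\sum m_{i,j}\frac{a_i+b_j}{2}.
\]
Their energies are the same sums with $a_i$, $b_j$ and $(a_i+b_j)/2$ squared. This proves $(a)$, and it shows that
\[
\frac{\en(\omega)+\en(\omega')}{2}-\en(\mu)=\frac14\sum m_{i,j}(a_i-b_j)^2 .
\]
If this vanishes, then $m_{i,j}=0$ whenever $a_i\neq b_j$. By the Claim, $F(\omega,t)$, $F(\omega',t)$ and their intersection then have the same order for every $t$. So $\omega=\omega'$, which proves $(b)$.
\end{proof}

\begin{corollary}\label{cor:mean}
Let $n$ be a power of $2$ and let $\omega_1,\dots,\omega_n$ be filtrations of $Q$. There is a filtration $\mu$ whose degree is the average of their degrees and such that, for every $\eta>0$, the inequality $\mu(x)>1-\eta/n$ implies $\omega_i(x)>1-\eta$ for all $i$.
\end{corollary}

\begin{proof}
Take means in pairs, repeatedly, and use Lemma~\ref{lemma:mean}~$(a)$ and~$(c)$.
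\end{proof}

\begin{corollary}\label{cor:canonical}
Let $D\leq Q$ and $0\leq\theta\leq1$, and let $\mathcal{F}$ be the set of filtrations $\omega$ with $\omega(x)\leq\theta$ for all $x\in Q\setminus D$. Among the members of $\mathcal{F}$ of largest degree, exactly one has least energy. It is invariant under every automorphism of $Q$ that maps $D$ to itself.
\end{corollary}

\begin{proof}
The set $\mathcal{F}$ is non-empty and compact, so such a member exists. A filtration $\omega$ lies in $\mathcal{F}$ if and only if $F(\omega,t)\leq D$ for all $t>\theta$. So $\mathcal{F}$ is closed under means, by Lemma~\ref{lemma:mean}~$(d)$. Uniqueness now follows from Lemma~\ref{lemma:mean}~$(a)$ and~$(b)$, and invariance follows from uniqueness.
\end{proof}

\section{Bounding the edge kernel}\label{sec:local}

Throughout this section $(\Gamma,G)\in\mathcal{S}(d)$, the local action is $L$, and $\{\alpha,\beta\}$ is an edge. Note that $G$ is arc-transitive.

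\begin{definition}\label{def:km}
Let $L$ be a semiprimitive group of degree $d$ that is not regular.
\begin{description}
\item[$(1)$] $k(L)$ is the least integer $k$ such that every non-trivial subgroup of a point stabiliser has $k$ conjugates (not necessarily distinct) generating a transitive subgroup of $L$.
\item[$(2)$] For a prime $p$, $m(L,p)$ is the least value of $\log|W|$, where $W$ ranges over the $p$-groups such that $|L:M|$ divides $|\Aut(W)|$ for some intransitive normal subgroup $M$ of $L$.
\end{description}
\end{definition}

The normal closure of a non-trivial subgroup of a point stabiliser is not semiregular, so it is transitive. We can therefore adjoin conjugates one at a time, each of them lowering the number of orbits. Hence $k(L)\leq d-1$, and $k(L)$ is at most the length of a longest chain of subgroups of $L$. Clearly $m(L,p)\geq1$.

\begin{lemma}\label{lemma:edge}
Suppose that $E_\alpha\leq G_\alpha$ is transitive on $\Gamma(\alpha)$ and that $E_\beta\leq G_\beta$ is transitive on $\Gamma(\beta)$. Then no non-trivial subgroup of $G_{\alpha\beta}$ is normalised by both $E_\alpha$ and $E_\beta$.
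\end{lemma}

\begin{proof}
Since $\Gamma$ is connected, $\langle E_\alpha,E_\beta\rangle$ is transitive on edges. So a subgroup of $G_{\alpha\beta}$ that it normalises fixes both ends of every edge.
\end{proof}

For a prime $p$, put $Q_\alpha=O_p(G_\alpha^{[1]})$. Both $Q_\beta$ and $G_\alpha^{[1]}$ are normal in $G_{\alpha\beta}$, so their intersection is a normal $p$-subgroup of $G_\alpha^{[1]}$. Thus
\begin{equation}\label{eq:cap}
Q_\beta\cap G_\alpha^{[1]}=Q_\alpha\cap Q_\beta .
\end{equation}
The next lemma is the Thompson--Wielandt theorem in the form of~\cite{Spiga12}. We include the short proof.

\begin{lemma}\label{lemma:TW}
If $G_{\alpha\beta}^{[1]}\neq1$, then there is a prime $p$ such that $G_{\alpha\beta}^{[1]}=Q_\alpha\cap Q_\beta$ and $Q_\beta$ acts non-trivially on $\Gamma(\alpha)$.
\end{lemma}

\begin{proof}
Write $X=G_{\alpha\beta}^{[1]}$. Suppose first that $Q_\alpha=1$ for every prime $p$. Then $G_\alpha^{[1]}$ has components. By Lemma~\ref{lemma:edge}, $G_\alpha^{[1]}$ and $G_\beta^{[1]}$ do not have the same set of components. So some component $J$ of $G_\beta^{[1]}$ is not contained in $G_\alpha^{[1]}$. Being a component of $G_{\alpha\beta}$, it centralises $G_\alpha^{[1]}$. The normal closure of $J$ in $G_\alpha$ is transitive on $\Gamma(\alpha)$ and centralises $X$. The same holds with $\alpha$ and $\beta$ exchanged, which contradicts Lemma~\ref{lemma:edge}.

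So $Q_\alpha\neq1$ for some $p$. By Lemma~\ref{lemma:edge} we have $Q_\alpha\neq Q_\beta$, and so by~\eqref{eq:cap} the group $Q_\beta$ acts non-trivially on $\Gamma(\alpha)$. Hence $\langle Q_\gamma\mid\gamma\in\Gamma(\alpha)\rangle$ is transitive on $\Gamma(\alpha)$. For each $\gamma\in\Gamma(\alpha)$, the group $X$ is subnormal in $G_{\alpha\gamma}$ and $Q_\gamma$ is a normal $p$-subgroup of $G_{\alpha\gamma}$. Therefore $O^p(X)=O^p(XQ_\gamma)$, and $Q_\gamma$ normalises $O^p(X)$. By symmetry and Lemma~\ref{lemma:edge}, $O^p(X)=1$. Thus $X$ is a normal $p$-subgroup of both $G_\alpha^{[1]}$ and $G_\beta^{[1]}$, and $X=Q_\alpha\cap Q_\beta$.
\end{proof}

\begin{notation}\label{not:1}
Assume that $G_{\alpha\beta}^{[1]}\neq1$, and fix $p$ as in Lemma~\ref{lemma:TW}. Let $P$ be the group induced by $Q_\beta$ on $\Gamma(\alpha)$. It is a non-trivial normal $p$-subgroup of a point stabiliser of $L$. We put
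\[
\tau=\log|P|=\log|Q_\beta:Q_\alpha\cap Q_\beta|,\qquad k=k(L),\qquad m=m(L,p).
\]

A \emph{system} is a family $\omega=(\omega_\gamma)_{\gamma\in V\Gamma}$, where $\omega_\gamma$ is a filtration of $Q_\gamma$ and $\omega_{\gamma^g}(x^g)=\omega_\gamma(x)$ for all $g\in G$ and $x\in Q_\gamma$. Every $G_\alpha$-invariant filtration of $Q_\alpha$ belongs to exactly one system. We write $\deg\omega$ for the common degree of the $\omega_\gamma$, and we put
\[
\varepsilon(\omega)=\max\{\omega_\beta(x)\mid x\in Q_\beta\setminus Q_\alpha\}.
\]
By arc-transitivity this does not depend on the choice of the arc $(\beta,\alpha)$.

Let $\omega_{\beta\to\alpha}$ be the function on $Q_\alpha$ that agrees with $\omega_\beta$ on $Q_\alpha\cap Q_\beta$ and is zero elsewhere. For $t>0$ its level sets are the groups $F(\omega_\beta,t)\cap Q_\alpha$. These are normal in $Q_\alpha$, since $Q_\alpha\leq G_\beta$. So $\omega_{\beta\to\alpha}$ is a filtration of $Q_\alpha$. The index of $F(\omega_\beta,t)\cap Q_\alpha$ in $F(\omega_\beta,t)$ is at most $|P|$, and it is $1$ for $t>\varepsilon(\omega)$. Hence
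\begin{equation}\label{eq:loss}
\deg\omega_{\beta\to\alpha}\geq\deg\omega-\tau\,\varepsilon(\omega).
\end{equation}
\end{notation}

The next proposition is the heart of the paper.

\begin{proposition}\label{prop:psi}
With Notation~\ref{not:1}, we have $\Psi(Q_\alpha)<12k\tau$.
\end{proposition}

\begin{proof}
Write $\Psi=\Psi(Q_\alpha)$, and let $n$ be the least power of $2$ with $n\geq k$. We shall show that $\Psi<6n\tau$, which suffices since $n<2k$.

\smallskip
\noindent\textsc{Claim~1. }There is a system $\kappa$ with $\deg\kappa=\Psi$ and $\varepsilon(\kappa)>0$.

\noindent By Corollary~\ref{cor:canonical} with $D=Q_\alpha$, there is a unique filtration $\kappa_\alpha$ of least energy among those of degree $\Psi$, and it is $G_\alpha$-invariant. Let $\kappa$ be its system, and suppose that $\varepsilon(\kappa)=0$. Then $F(\kappa_{\beta\to\alpha},t)=F(\kappa_\beta,t)$ for all $t>0$. So $\kappa_{\beta\to\alpha}$ has the same degree and energy as $\kappa_\alpha$, and hence equals $\kappa_\alpha$. For every $t>0$, the group $F(\kappa_\alpha,t)=F(\kappa_\beta,t)$ is then normal in both $G_\alpha$ and $G_\beta$, so it is trivial by Lemma~\ref{lemma:edge}. This gives $\Psi=0$, contrary to Lemma~\ref{lemma:psi}~$(a)$.~$_\blacksquare$

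\smallskip
By compactness we can choose a system $\omega$ maximising $\deg\omega+\tau\varepsilon(\omega)$. Put $\delta=\deg\omega$ and $\varepsilon=\varepsilon(\omega)$. Claim~1 gives
\begin{equation}\label{eq:choice}
\delta+\tau\varepsilon>\Psi\geq\delta ,
\end{equation}
so $\varepsilon>0$. For each vertex $\gamma$, define
\[
Y_\gamma=F(\omega_\gamma,\varepsilon)\qquad\text{and}\qquad E_\gamma=\langle Y_{\gamma'}\mid\gamma'\in\Gamma(\gamma)\rangle .
\]
Both are normal subgroups of $G_\gamma$. By the definition of $\varepsilon$ and by~\eqref{eq:cap}, the group $Y_\beta$ fixes $\beta$ and acts non-trivially on $\Gamma(\alpha)$. So there are $\beta_1,\dots,\beta_n\in\Gamma(\alpha)$ such that $\langle Y_{\beta_1},\dots,Y_{\beta_n}\rangle$ is transitive on $\Gamma(\alpha)$. This group then contains $Y_\gamma$ for every $\gamma\in\Gamma(\alpha)$, so it equals $E_\alpha$. In particular, $E_\alpha$ is transitive on $\Gamma(\alpha)$.

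\smallskip
\noindent\textsc{Claim~2. }There is a system $\nu$ with $\deg\nu\geq\delta-\tau\varepsilon$ such that, for every vertex $\gamma$, each $x\in Q_\gamma$ with $\nu_\gamma(x)>1-\varepsilon/n$ centralises $E_\gamma$.

\noindent Apply Corollary~\ref{cor:mean} to the filtrations $\omega_{\beta_1\to\alpha},\dots,\omega_{\beta_n\to\alpha}$ of $Q_\alpha$. By~\eqref{eq:loss}, the resulting filtration $\mu$ has degree at least $\delta-\tau\varepsilon$. Suppose that $\mu(x)>1-\varepsilon/n$. Then $\omega_{\beta_i\to\alpha}(x)>1-\varepsilon\geq0$ for each $i$. So $x\in Q_{\beta_i}$ and $\omega_{\beta_i}(x)>1-\varepsilon$, and therefore $x$ centralises $Y_{\beta_i}$. Hence $x$ centralises $E_\alpha$.

Thus $\mu$ lies in the set $\mathcal{F}$ of Corollary~\ref{cor:canonical} for $D=C_{Q_\alpha}(E_\alpha)$ and $\theta=1-\varepsilon/n$. Since $D$ is normal in $G_\alpha$, that corollary provides a $G_\alpha$-invariant member $\nu_\alpha$ of $\mathcal{F}$ with $\deg\nu_\alpha\geq\deg\mu$. Its system has the required properties.~$_\blacksquare$

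\smallskip
The choice of $\omega$ gives $\tau\varepsilon(\nu)\leq\delta+\tau\varepsilon-\deg\nu$. So, by~\eqref{eq:loss} and Claim~2,
\[
\deg\nu_{\beta\to\alpha}\geq2\deg\nu-\delta-\tau\varepsilon\geq\delta-3\tau\varepsilon .
\]
Let $\xi$ be the mean of $\nu_\alpha$ and $\nu_{\beta\to\alpha}$. Using~\eqref{eq:choice}, we get
\[
\deg\xi\geq\delta-2\tau\varepsilon>\Psi-3\tau\varepsilon .
\]
By Lemma~\ref{lemma:psi}~$(b)$, some $x\neq1$ has $\xi(x)>1-3\tau\varepsilon/\Psi$. By Lemma~\ref{lemma:mean}~$(c)$, both $\nu_\alpha(x)$ and $\nu_{\beta\to\alpha}(x)$ exceed $1-6\tau\varepsilon/\Psi$.

Suppose that $\Psi\geq6n\tau$. Then both values exceed $1-\varepsilon/n\geq0$. So $x$ lies in $Q_\alpha\cap Q_\beta$, and by Claim~2 it centralises $E_\alpha$ and $E_\beta$. This contradicts Lemma~\ref{lemma:edge}.
\end{proof}

We now turn this into a bound on the edge kernel. The parameter $m$ is what will make the bound sharp when $L$ involves a large alternating group.

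\begin{theorem}\label{thm:general}
With Notation~\ref{not:1}, there is a positive integer $r$ such that
\[
r\leq2+\frac{24k\tau}{m},\qquad G_\alpha^{[r+1]}=1\qquad\text{and}\qquad\log|G_{\alpha\beta}^{[1]}|\leq2k\tau r .
\]
\end{theorem}

\begin{proof}
Let $r\geq1$ be the largest integer with $Q_\alpha\cap G_\alpha^{[r]}\neq1$. Since
\[
G_\alpha^{[r+1]}\leq G_\alpha^{[2]}\leq G_{\alpha\beta}^{[1]}\leq Q_\alpha,
\]
we have $G_\alpha^{[r+1]}=1$. For each vertex $\gamma$, put $Z_\gamma=Z(Q_\gamma)\cap G_\gamma^{[r]}$. This is a normal subgroup of $G_\gamma$. It is non-trivial, because $Q_\gamma\cap G_\gamma^{[r]}$ is a non-trivial normal subgroup of the $p$-group $Q_\gamma$.

If $\dist(\gamma,\gamma')<r$, then $Z_\gamma\leq Q_{\gamma'}$, as we see by applying~\eqref{eq:cap} along a shortest path from $\gamma$ to $\gamma'$. In particular, $Z_\gamma$ and $Z_{\gamma'}$ then commute. Define
\[
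V_\alpha^i=\langle Z_\gamma\mid\dist(\alpha,\gamma)\leq i\rangle\qquad\text{and}\qquad s=\lfloor(r-1)/2\rfloor .
\]
For $i\leq s$, the group $V_\alpha^i$ is abelian, lies in $Q_\alpha$ and is normal in $G_\alpha$.

\smallskip
\noindent\textsc{Claim~1. }$\log|V_\alpha^{i+1}:V_\alpha^i|\geq m$ for $0\leq i<s$.

\noindent Let $W=V_\alpha^{i+1}/V_\alpha^i$, and suppose that $C_{G_\alpha}(W)$ is transitive on $\Gamma(\alpha)$. This centraliser normalises each subgroup between $V_\alpha^i$ and $V_\alpha^{i+1}$. So the subgroups $V_\alpha^iV_\gamma^i$ with $\gamma\in\Gamma(\alpha)$ are all equal. As they generate $V_\alpha^{i+1}$, we get $V_\alpha^{i+1}=V_\alpha^iV_\beta^i$. By symmetry this is also $V_\beta^{i+1}$, which contradicts Lemma~\ref{lemma:edge}.

Hence the image $M$ of $C_{G_\alpha}(W)$ in $L$ is an intransitive normal subgroup. Since $|L:M|$ divides $|G_\alpha:C_{G_\alpha}(W)|$, it divides $|\Aut(W)|$. So $\log|W|\geq m$.~$_\blacksquare$

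\smallskip
By Claim~1, Lemma~\ref{lemma:psi}~$(a)$ and Proposition~\ref{prop:psi}, we have $sm\leq\log|V_\alpha^s|<12k\tau$. Hence $r\leq2s+2\leq2+24k\tau/m$.

\smallskip
\noindent\textsc{Claim~2. }Some $D_\alpha\leq G_\alpha$ is transitive on $\Gamma(\alpha)$ and satisfies $|Q_\alpha:C_{Q_\alpha}(D_\alpha)|\leq|P|^{kr}$.

\noindent Each $Z_\gamma$ fixes the ball of radius $r$ about $\gamma$, but not the ball of radius $r+1$. By vertex-transitivity, there is a vertex $\gamma$ at distance $r$ from $\alpha$ such that $Z_\gamma$ acts non-trivially on $\Gamma(\alpha)$. Let $\alpha=\gamma_0,\gamma_1,\dots,\gamma_r=\gamma$ be a path. The group $Z_\gamma$ centralises $Q_{\gamma_0}\cap\dots\cap Q_{\gamma_r}$, which has index at most $|P|^r$ in $Q_\alpha$. Also $Z_\gamma$ fixes $\gamma_1\in\Gamma(\alpha)$. So $k$ suitable $G_\alpha$-conjugates of $Z_\gamma$ generate a group $D_\alpha$ that is transitive on $\Gamma(\alpha)$. Intersecting their centralisers in $Q_\alpha$ gives the bound.~$_\blacksquare$

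\smallskip
Take $D_\alpha$ as in Claim~2, and likewise $D_\beta$. The elements of $G_{\alpha\beta}^{[1]}=Q_\alpha\cap Q_\beta$ that centralise both form a subgroup of index at most $|P|^{2kr}$. By Lemma~\ref{lemma:edge}, this subgroup is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
By~\eqref{eq:basic} we may assume that $G_{\alpha\beta}^{[1]}\neq1$. We have $k\leq d-1$ and $m\geq1$. A $p$-group of degree $d-1$ has order at most $2^{d-2}$, so $k\tau<d^2$. Theorem~\ref{thm:general} gives $\log|G_{\alpha\beta}^{[1]}|\leq2d^2(2+24d^2)\leq50d^4$, and~\eqref{eq:basic} completes the proof.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

In this section $L$ is a semiprimitive group of degree $d$ that is not regular, $L_x$ is a point stabiliser, and $\lambda=\log d$. We use the following published results.

\begin{description}
\item[$(R1)$] (Zenkov~\cite{Zenkov}) If $S$ is a Sylow $p$-subgroup of a finite group $H$, then $S\cap S^g\cap S^h=O_p(H)$ for some $g,h\in H$.
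\item[$(R2)$] (Mar\'oti~\cite[Theorem~1.1]{Maroti}) Let $H$ be primitive of degree $n$. Then $|H|<n^{1+\log n}$, or $H$ is one of four Mathieu groups, or $\Alt(j)^l\leq H\leq\Sym(j)\wr\Sym(l)$ in the product action on $l$-tuples of $i$-subsets, with $n=\binom ji^l$ and $1\leq i\leq j/2$.
\item[$(R3)$] (Babai~\cite{Babai}) Every chain of subgroups of $\Sym(n)$ has length less than $2n$.
\item[$(R4)$] (Wolf~\cite{Wolf}) A nilpotent group acting faithfully and completely reducibly on a non-zero finite vector space $V$ has order less than $|V|^2$.
\item[$(R5)$] (see~\cite[Theorem~5.2A]{DM}) Let $j$ be sufficiently large and let $H\leq\Alt(j)$ have index less than $\binom j3$. Then, for some set $\Delta$ of at most two points, $H$ lies between the pointwise and the setwise stabiliser of $\Delta$ in $\Alt(j)$.
\end{description}

\begin{lemma}\label{lemma:P}
If $P$ is a normal $p$-subgroup of $L_x$, then $|P|\leq d^2$.
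\end{lemma}

\begin{proof}
We first check that $R=O_p(L)$ is semiregular. Otherwise $R$ is transitive and $R_x\neq1$. A maximal subgroup of $R$ containing $R_x$ is intransitive and normal in $R$, so it contains all the point stabilisers of $R$. These therefore generate a normal subgroup of $L$ that is neither transitive nor semiregular, a contradiction. Hence $P\cap O_p(L)=1$.

Let $S$ be any Sylow $p$-subgroup of $L$. Then $PS_x$ is a $p$-group, so
\[
|P:P\cap S|=|PS_x:S_x|\leq|S:S_x|\leq d .
\]
Now choose $S$ containing $P$, and take $g,h$ as in $(R1)$. Then $P\cap S^g\cap S^h=1$, and so $|P|\leq d^2$.
\end{proof}

\begin{lemma}\label{lemma:L}
If $d$ is sufficiently large, then one of the following holds.
\begin{description}
\item[$(A)$] $\log|L|\leq3\lambda^2$.
\item[$(B)$] There are integers $j>\lambda$ and $l\leq\lambda$ such that $\Alt(j)$ is a composition factor of $L$ and:
\begin{itemize}
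\item[$(i)$] $\log|L|\leq3j\lambda$ and $k(L)\leq3jl$;
\item[$(ii)$] $m(L,p)\geq j/10$ for every prime $p$;
\item[$(iii)$] $j\leq\sqrt{2d}+1$, unless $L$ contains $\Alt(d)$;
\item[$(iv)$] if $j>\sqrt d/\lambda^4$ and $P$ is a non-trivial normal $p$-subgroup of $L_x$, then $l=1$ and $|P|=2$.
\end{itemize}
\end{description}
\end{lemma}

\begin{proof}
Let $N$ be a maximal intransitive normal subgroup of $L$. It is semiregular, so $|N|\leq d$. The image $H$ of $L_x$ in $L/N$ is isomorphic to $L_x$ and has index $d/|N|$. Choose a maximal subgroup of $L$ containing $L_xN$. Its core is intransitive and contains $N$, so it equals $N$. Thus $L/N$ has a faithful primitive action, of degree at most $d/|N|$, in which $H$ fixes a point.

We apply $(R2)$ to this action. In the first two cases $(A)$ holds, as $d$ is large. In the third we have $\binom ji^l\leq d/|N|$. So $j^l\leq d$ and $l\leq\lambda$, and
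\[
\log|L|\leq\lambda+jl\log j+l\log l\leq\lambda+j\lambda+\lambda^2 .
\]
If $j\leq\lambda$, this gives $(A)$. From now on $j>\lambda$, and we prove $(B)$.

$(i)$ The bound on $|L|$ has just been shown. Since $L/N$ embeds in $\Sym(jl)$, it follows from $(R3)$ that every chain of subgroups of $L$ has length at most $\lambda+2jl\leq3jl$.

$(ii)$ Let $M$ and $W$ be as in Definition~\ref{def:km}. Since $|M|\leq d<2^j<|\Alt(j)|$, the group $\Alt(j)$ is a composition factor of $L/M$. So $|\Alt(j)|$ divides $|\Aut(W)|$. Choose $q\in\{2,3\}$ with $q\neq p$. A Sylow $q$-subgroup of $\Aut(W)$ has order at least $2^{j/5}$, and it acts faithfully and completely reducibly on $W/\Phi(W)$. By $(R4)$, $|W|^2\geq2^{j/5}$.

$(iii)$ Suppose that $j>\sqrt{2d}+1$. Then $d<\binom j2$, so $l=i=1$ and $|N|\leq d/j<j/2$. The group $H$ has index less than $j/2$ in a point stabiliser of $L/N$, so it contains $\Alt(j-1)$. Let $A\cong\Alt(j-1)$ be the corresponding subgroup of $L_x$. As $A$ is simple and $|A|>|\Aut(N)|$, it centralises $N$.

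Let $K$ be the normal closure of $A$ in $L$. Then $K$ is perfect, centralises $N$ and maps onto $\Alt(j)$, so it is $\Alt(j)$ or its double cover. In the double cover a product of two disjoint transpositions lifts to elements of order $4$, whereas it lifts to an involution of $A$. Hence $K\cong\Alt(j)$. Since $K$ is not semiregular, it is transitive. Its point stabiliser contains the maximal subgroup $A$, so $d=j$ and $K=\Alt(d)$.

$(iv)$ Here $d<j^2\lambda^8$. As $d$ is large, this gives $d<\binom j3$ and $\lambda^8<j-1$, and therefore $l\leq2$. We identify $P$ with its image in $H$.

Suppose that $l=2$. Then $i=1$, and $H\cap\Alt(j)^2$ is a subgroup of $\Alt(j-1)^2$ of index at most $d/j^2<j-1$. So it equals $\Alt(j-1)^2$. This normal subgroup of $H$ meets $P$ trivially, so $P$ centralises it. But its centraliser in $\Sym(j)\wr\Sym(2)$ is trivial, a contradiction.

So $l=1$. Apply $(R5)$ to $H\cap\Alt(j)$. The complement of $\Delta$ is the unique largest orbit of this group, so $H$ preserves it. The alternating group on that complement is thus normal in $H$, and it is centralised by $P$. Hence $P\leq\Sym(\Delta)$ and $|P|=2$.
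\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:kernel}}\label{sec:proofs}

We keep $\lambda=\log d$. All implied constants are absolute.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
If $G_{\alpha\beta}^{[1]}=1$, then $G_\alpha^{[2]}=1$ and there is nothing to prove. So we adopt Notation~\ref{not:1} and take $r$ from Theorem~\ref{thm:general}. Since $k\tau<d^2$, that theorem deals with any finite set of valencies, at the cost of increasing $C$. We may therefore assume that $d$ is large. By Lemma~\ref{lemma:P}, $\tau\leq2\lambda$.

Suppose that Lemma~\ref{lemma:L}~$(A)$ holds. Then $k\leq\log|L|\leq3\lambda^2$, so $k\tau\leq6\lambda^3$. Theorem~\ref{thm:general} gives
\[
r=O(\lambda^3)\qquad\text{and}\qquad\log|G_{\alpha\beta}^{[1]}|=O(\lambda^6).
\]
All three parts follow in this case.

Suppose that Lemma~\ref{lemma:L}~$(B)$ holds. Then Part~$(2)$ does not apply. From $k\leq3jl$ and $m\geq j/10$ we obtain
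\[
r\leq2+720\,l\tau=O(\lambda^2)\qquad\text{and}\qquad\log|G_{\alpha\beta}^{[1]}|\leq6jl\tau r=O(jl^2\tau^2).
\]
The first estimate proves Part~$(3)$. If $j\leq\sqrt d/\lambda^4$, then $jl^2\tau^2\leq4\sqrt d$, and Part~$(1)$ follows. Otherwise $l=\tau=1$, by Lemma~\ref{lemma:L}~$(B)(iv)$. As $P\neq1$, the group $L$ does not contain $\Alt(d)$. So $j\leq\sqrt{2d}+1$ by Lemma~\ref{lemma:L}~$(B)(iii)$, and Part~$(1)$ follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be large, and suppose first that $L$ does not contain $\Alt(d)$. Then $\log|L|=O(\sqrt d\,\lambda)$. This is clear if $L$ is regular, and otherwise it follows from Lemma~\ref{lemma:L}. By~\eqref{eq:basic} and Theorem~\ref{thm:kernel}~$(1)$, we get $\log|G_\alpha|=O(\sqrt d\,\lambda)$. This proves Part~$(2)$. It also shows that $|G_\alpha|<d!(d-1)!$ in this case.

Now suppose that $L$ contains $\Alt(d)$. A point stabiliser of $L$ has no non-trivial normal subgroup of prime power order, so $G_{\alpha\beta}^{[1]}=1$ by Lemma~\ref{lemma:TW}. Hence~\eqref{eq:basic} gives $|G_\alpha|\leq d!(d-1)!$. Equality forces $L=\Sym(d)$ and $G_\alpha^{[1]}\cong\Sym(d-1)$. The latter group has trivial centre and no outer automorphisms, so it is a direct factor of $G_\alpha$. Thus $G_\alpha\cong\Sym(d)\times\Sym(d-1)$.
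\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:1}
Let $\Gamma$ be the complete bipartite graph $K_{d,d}$ and let $G=\Sym(d)\wr\Sym(2)$. The local action is $\Sym(d)$ and $|G_\alpha|=d!(d-1)!$. So Theorem~\ref{thm:main}~$(1)$ cannot be improved for any $d$, even for $2$-transitive local actions.
\end{example}

\begin{example}\label{ex:2}
This example shows that Theorem~\ref{thm:main}~$(2)$ and Theorem~\ref{thm:kernel}~$(1)$ are sharp up to the constant. Let $j\geq5$, and give $\mathbb{F}_7^j$ the standard bilinear form. A \emph{frame} is the set of $j$ lines spanned by the vectors of an orthonormal basis $e_1,\dots,e_j$. Since $2=3^2$ in $\mathbb{F}_7$, replacing two lines $\langle e_a\rangle,\langle e_b\rangle$ of a frame by $\langle e_a+e_b\rangle,\langle e_a-e_b\rangle$ gives another frame. We declare the two frames adjacent. This relation is symmetric, and it defines a graph of valency $d=\binom j2$ on which the orthogonal group acts vertex-transitively.

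Let $\Gamma$ be the connected component containing the standard frame $\alpha$, and let $G$ be the group induced on $\Gamma$ by its stabiliser in the orthogonal group. The isometries fixing $\alpha$ are the signed permutation matrices. They act on $\Gamma(\alpha)$ as $\Sym(j)$ acts on pairs, and this action is primitive. Its kernel consists of the diagonal sign matrices.

Let $\beta$ be the neighbour of $\alpha$ given by $\{a,b\}$. A diagonal sign matrix fixes $\Gamma(\beta)$ pointwise if and only if it fixes each line of $\beta$, that is, if and only if its entries in positions $a$ and $b$ agree. It follows that only $\pm I$ act trivially on $\Gamma$, and that
\[
|G_\alpha|=2^{j-1}j!\qquad\text{and}\qquad|G_{\alpha\beta}^{[1]}|=2^{j-2}.
\]
Since $j>\sqrt{2d}$, the edge kernel has order greater than $2^{\sqrt{2d}-2}$, and $\log|G_\alpha|$ has order of magnitude $\sqrt d\log d$.
\end{example}

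\begin{example}\label{ex:3}
Let $n\geq5$. Take as vertices the maximal totally singular subspaces of a $2n$-dimensional orthogonal space of plus type over $\mathbb{F}_2$, two of them being adjacent when they meet in dimension $n-1$. This is the dual polar graph of type $D_n(2)$, and we let $G$ be the full orthogonal group.

The valency is $d=2^n-1$, and the local action is the $2$-transitive action of $\mathrm{GL}_n(2)$ on hyperplanes. The group $G_\alpha^{[1]}$ is the unipotent radical of $G_\alpha$, of order $2^{n(n-1)/2}$. It induces on $\Gamma(\beta)$ a group of order $2^{n-1}$. Hence $|G_{\alpha\beta}^{[1]}|=2^{(n-1)(n-2)/2}$. So in Theorem~\ref{thm:kernel}~$(2)$ the logarithm of the order of the edge kernel can have order of magnitude $\log^2d$.
\end{example}

\end{document}
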